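\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cov}[1]{[\![#1]\!]}

\begin{document}

\title[$K$-convexity estimates]{$K$-convexity estimates with optimal dependence\\ on the type constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how large the $K$-convexity constant of a Banach space $X$ can be in terms of its type $p$ constant. For all $1<p\le 2$ we prove that
\begin{equation}\label{eq:star}\tag{$\star$}
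K(X)\le C\,p'\log(p')\,T_p(X)^{p'/2},\qquad \tfrac1p+\tfrac1{p'}=1,
\end{equation}
with a universal constant $C$. For every $p$ and every size of the type constant, \eqref{eq:star} is optimal up to the factor $C\log p'$. One can regard $K$-convexity as an averaged Burkholder--Davis--Gundy inequality for the Gaussian characteristic of a covariation form. The proof uses no holomorphic semigroups, and it gives a short new proof of Pisier's $K$-convexity theorem.

As a consequence, every real Banach space $X$ contains a $(1+\varepsilon)$-isomorphic copy of $\ell^1_n$ for all $n\le c(\varepsilon)K(X)^2$, and the exponent $2$ is sharp. By a related argument we show that the decoupling inequality for Paley--Walsh martingales implies the decoupling inequality for all adapted sequences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Pis82} Pisier proved that a Banach space is $K$-convex if and only if it has nontrivial type, which settled a problem of Maurey and Pisier \cite{MP76}. Let us recall these notions. Throughout, $(r_i)$ are independent random signs and $\|\cdot\|_2$ is the norm of $L^2(\Omega;X)$. The \emph{type $p$ constant} $T_p(X)$, $1<p\le2$, is the least $T$ such that
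\[
\Bigl\|\sum_i r_ix_i\Bigr\|_2\le T\Bigl(\sum_i\|x_i\|^p\Bigr)^{1/p}
\]
for all finite sequences in $X$. The \emph{$K$-convexity constant} $K(X)$ is the least $K$ such that
\[
\Bigl\|\sum_{i=1}^n r_i\,\E(r_if)\Bigr\|_2\le K\|f\|_2
\]
for all $n$ and all $X$-valued functions $f$ of $r_1,\dots,r_n$. Pisier's theorem says that $K(X)$ is finite whenever $T_p(X)$ is finite for some $p>1$.

The size of $K(X)$ is well understood in two situations. For $p=2$ a classical central limit argument gives $K(X)\lesssim T_2(X)$. For an $n$-dimensional space one has $K(X)\lesssim\log(n+1)$ by Pisier \cite{Pis80}, and this is sharp by Bourgain \cite{Bou84}. For $p<2$ much less is known. The spaces $\ell^\infty_n$ show that a general bound has to grow at least like $T_p(X)^{p'/2}$. The proof in \cite{Pis82} (see also \cite{Mau03,HNVW2}) extends the heat semigroup of the cube holomorphically to a sector, which shrinks as $T_p(X)$ grows. It then recovers the Rademacher projection at a cost exponential in the reciprocal of the angle. To our knowledge, no bound polynomial in $T_p(X)$ has been available for any $p<2$.

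This gap matters for two reasons. First, $K(X)$ is the loss in the basic duality arguments of the local theory, such as the duality between type and cotype \cite{MP76} and the $\ell$-position \cite{FT79}, while the type constant is the quantity that one can usually compute. Second, $K$-convexity is the working hypothesis in much of vector-valued and metric analysis (see e.g.\ \cite{HNVW2,MN08}), and the constants there inherit the bound. For recent related work we refer to \cite{OAI26}, where $K$-convexity is characterized by the cotypes of $X$ and $X^*$ under the approximation property, and to \cite{vN26} on vector-valued Ornstein--Uhlenbeck operators.

\medskip

This leads to the following question. \emph{What is the largest possible $K$-convexity constant of a space with a given type $p$ constant?} Our main result answers it up to a factor of order $\log p'$.

\begin{theorem}\label{thm:main}
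There are universal constants $c,C>0$ such that the following holds for all $1<p\le2$.
\begin{enumerate}
\item[(i)] Every Banach space $X$ of type $p$ satisfies
\[
K(X)\le C\,p'\log(p')\,T_p(X)^{p'/2}.
\]
\item[(ii)] For every $T\ge1$ there is a finite dimensional space $X$ with
\[
T_p(X)\le T\qquad\text{and}\qquad K(X)\ge c\,p'\,T^{p'/2}.
\]
\end{enumerate}
\end{theorem}

We describe the steps of the proof. Our notation is taken from Yaroslavtsev \cite{Y20}. He measures an $X$-valued martingale $M$ by the Gaussian characteristic $\gamma(\cov M)$ of its covariation bilinear form, and proves that
\begin{equation}\label{eq:BDG}
\E\sup_{s\le t}\|M_s\|^2\eqsim_X\E\gamma(\cov M_t)^2,\qquad M_0=0,
\end{equation}
when $X$ is a UMD space. In particular, martingales with the same covariation form can be exchanged for one another. In Section \ref{sec:gauss} we identify $K(X)$, up to a universal factor, with the best constant in an averaged form of the lower estimate in \eqref{eq:BDG}.

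In Section \ref{sec:prelim} we exchange the driving Brownian motion $W$ for other processes which have the same covariation form, but a prescribed covariation with $W$. Covariations add up over disjoint time intervals, and this lets us multiply estimates obtained on different intervals. On a single interval, type gives a small gain for a symmetric difference of the Ornstein--Uhlenbeck operators. In Section \ref{sec:upper} we collect this gain on $k$ intervals and apply the unknown $K$-convexity estimate on two more. Taylor's formula then gives a quadratic inequality for the constant. In finite dimensions the constant is finite a priori, and the inequality forces the desired bound.

Two of the ingredients are classical: averaging over independent copies, which underlies the case $p=2$, and splitting a Gaussian vector into independent pieces, which is the usual way to control higher chaoses. Absorbing an a priori finite constant is familiar from \cite{Pis80}. The quadratic inequality \eqref{eq:quadratic} appears to be new.

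\smallskip

Section \ref{sec:ram} contains the proof of Theorem \ref{thm:main}(ii), which interpolates Bourgain's example \cite{Bou84} with a quotient of $L^q$, and three ramifications:
\begin{itemize}
\item $X$ contains almost isometric copies of $\ell^1_n$ with $n$ of order $K(X)^2$;
\item if the von Neumann--Jordan constant of $X$ is at most $2(1-\varepsilon)$, then $K(X)\lesssim\varepsilon^{-1}\log(1/\varepsilon)$;
\item the $X$-valued Ornstein--Uhlenbeck semigroup is bounded on a sector whose angle is at least of order $1/K(X)$.
\end{itemize}

Section \ref{sec:app} is devoted to applications and to the upper estimate in \eqref{eq:BDG}. Decoupling inequalities in Banach spaces were studied by Garling \cite{Gar90} for Paley--Walsh martingales, and by Cox and Veraar \cite{CV11} for general adapted sequences. Cox and Geiss \cite{CG21} examined how they depend on the admissible conditional distributions. As far as we know, it has been open whether the Paley--Walsh case implies the general one. In Theorem \ref{thm:dec} we prove that it does, by an absorption argument for the Gaussian characteristic of a random covariation form.

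Finally, we note that we do not know whether the factor $\log p'$ in Theorem \ref{thm:main}(i) can be removed.

\section{Gaussian characteristics and $K$-convexity}\label{sec:gauss}

Banach spaces are real and nonzero unless stated otherwise, and complex spaces are regarded as real ones. We write $(g_i)$ for independent standard Gaussian variables and $\mu_N$ for the standard Gaussian measure on $\R^N$.

\subsection{Basic definitions}
Let $V$ be the covariance bilinear form of a centered $X$-valued Gaussian variable $\xi$. Following \cite[Section 3]{Y20}, we call $\gamma(V):=\|\xi\|_2$ the \emph{Gaussian characteristic} of $V$. It is monotone in $V$. For forms of finite rank,
\[
\gamma\Bigl(\sum_ix_i\otimes x_i\Bigr)=\Bigl\|\sum_ig_ix_i\Bigr\|_2 .
\]
The covariation form of a martingale $M$ is $\cov M_t(x^*,y^*)=[\langle M,x^*\rangle,\langle M,y^*\rangle]_t$.

Let $W$ be a standard Brownian motion in $\R^N$, and let $M$ be an $X$-valued $L^2$-martingale for the same filtration. Put
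\[
u_i:=\E(W^i_1M_1),\qquad V_M:=\sum_{i=1}^Nu_i\otimes u_i .
\]
Thus $\langle u_i,x^*\rangle=\E[\langle M,x^*\rangle,W^i]_1$ is the mean covariation of $M$ with $W$. We denote by $\kappa(X)$ the least $\kappa$ such that
\begin{equation}\label{eq:meanBDG}
\gamma(V_M)\le\kappa\|M_1\|_2
\end{equation}
for all such $N$, $W$ and $M$.

\begin{remark}
Inequality \eqref{eq:meanBDG} is an averaged form of the lower estimate in \eqref{eq:BDG}. Indeed, let $X$ be finite dimensional and define $U:X^*\to\R^N$ by $Ux^*=[\langle M,x^*\rangle,W]_1$. By the Kunita--Watanabe inequality, the form $\langle Ux^*,Uy^*\rangle$ is dominated by $\cov M_1$. Its Gaussian characteristic is a norm of $U$, so Jensen's inequality gives $\gamma(V_M)\le\E\gamma(\cov M_1)$.
\end{remark}

\subsection{Basic properties of $\kappa(X)$}
Replacing $M_1$ by $\E(M_1|W_1)=f(W_1)$ does not change the vectors $u_i$. Hence $\kappa(X)$ is the supremum over $N$ of the norms on $L^2(\mu_N;X)$ of the projections
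\[
\Pi f(x):=\sum_{i=1}^Nx_i\int y_if(y)\ud\mu_N(y).
\]
In other words, it is the Gaussian $K$-convexity constant. The next lemma is standard.

\begin{lemma}\label{lem:basic}
We have $K(X)\le\frac\pi2\kappa(X)$. Moreover, $\kappa(X)$ is the supremum of $\kappa(E)$ over the finite dimensional subspaces $E\subset X$, and each $\kappa(E)$ is finite.
\end{lemma}

\begin{proof}
Given $f:\{-1,1\}^N\to X$, put $F(x)=f(\operatorname{sgn}x_1,\dots,\operatorname{sgn}x_N)$. The conditional expectation of $\Pi F$ given the signs is $\frac2\pi$ times the Rademacher projection of $f$. This proves the first claim. The second follows from the density of simple functions. The third holds because $E$ is isomorphic to a Hilbert space, for which $\kappa=1$.
\end{proof}

We will use type only through a fixed number of vectors. Let $\nu_m(X)\le1$ be the least $\nu$ such that
\begin{equation}\label{eq:nu}
\Bigl\|\frac1m\sum_{i=1}^mr_ix_i\Bigr\|_2\le\nu\Bigl(\frac1m\sum_{i=1}^m\|x_i\|^2\Bigr)^{1/2},\qquad x_1,\dots,x_m\in X.
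\end{equation}
This constant does not increase when we pass to a subspace. By H\"older's inequality,
\begin{equation}\label{eq:nutype}
\nu_m(X)\le T_p(X)\,m^{-1/p'}.
\end{equation}

\section{Preliminaries}\label{sec:prelim}

In this section $X$ is finite dimensional. We work with polynomials $f:\R^N\to X$, which are dense in $L^2(\mu_N;X)$.

\subsection{Ornstein--Uhlenbeck operators}
Let $\Pi_n$ be the projection onto the Hermite polynomials of degree $n$, so that $\Pi_1=\Pi$. Put $P_\rho f=\sum_n\rho^n\Pi_nf$, which is a polynomial in $\rho$. Suppose that $\xi$ and $\eta$ are jointly Gaussian standard vectors in $\R^N$ with $\E(\xi\otimes\eta)=\rho I$. Then Mehler's formula states that
\begin{equation}\label{eq:Mehler}
\E(f(\xi)|\eta)=P_\rho f(\eta).
\end{equation}
In particular, $P_\rho$ is a contraction for $-1\le\rho\le1$.

For a linear functional $\ell$ on the polynomials in $\rho$ we define
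\[
P[\ell]f:=\sum_n\ell(\rho^n)\Pi_nf,\qquad \|\ell\|_X:=\sup_{N\ge1}\|P[\ell]\|_{L^2(\mu_N;X)\to L^2(\mu_N;X)}.
\]
Thus $P[\ell]f$ is obtained by applying $\ell$ to $\rho\mapsto P_\rho f$. For $\partial(\varphi):=\varphi'(0)$ we have $P[\partial]=\Pi$, and therefore
\begin{equation}\label{eq:partial}
\|\partial\|_X=\kappa(X).
\end{equation}

\subsection{Additivity of covariations}

\begin{lemma}\label{lem:blocks}
Let $w_1,\dots,w_k>0$ satisfy $w_1+\dots+w_k\le1$, and let $\ell_1,\dots,\ell_k$ be functionals with $\|\ell_j\|_X<\infty$. Define
\[
\ell(\varphi):=(\ell_1\otimes\dots\otimes\ell_k)\bigl(\varphi(w_1\rho_1+\dots+w_k\rho_k)\bigr),
\]
where $\ell_j$ acts in the variable $\rho_j$. Then $\|\ell\|_X\le\prod_{j=1}^k\|\ell_j\|_X$.
\end{lemma}

\begin{proof}
Let $W$ and $W'$ be independent Brownian motions in $\R^N$. Divide $[0,1]$ into intervals $I_0,\dots,I_k$ with $|I_j|=w_j$ for $j\ge1$. We omit $I_0$ if its length is zero. Let $G_j$ be the increment of $W$ over $I_j$, divided by $|I_j|^{1/2}$. For a polynomial $f$ we write $f(W_1)=F(G_0,\dots,G_k)$, where $F$ is again a polynomial.

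Fix $\rho_1,\dots,\rho_k\in[-1,1]$, put $\rho_0=0$, and let $\rho(s)=\rho_j$ on $I_j$. Consider
\[
\widetilde W_t:=\int_0^t\rho(s)\ud W_s+\int_0^t\sqrt{1-\rho(s)^2}\ud W'_s .
\]
Then $\cov{\widetilde W}=\cov W$, so $\widetilde W$ is a Brownian motion. Its covariation with $W$ at time $1$ is $(\sum_jw_j\rho_j)I$. Applying \eqref{eq:Mehler} on each interval, we get
\[
\E(f(\widetilde W_1)|G_0,\dots,G_k)=(P_0\otimes P_{\rho_1}\otimes\dots\otimes P_{\rho_k})F(G_0,\dots,G_k).
\]
We condition on $W_1$ and apply \eqref{eq:Mehler} to the pair $(\widetilde W_1,W_1)$:
\[
P_{w_1\rho_1+\dots+w_k\rho_k}f(W_1)=\E\bigl((P_0\otimes P_{\rho_1}\otimes\dots\otimes P_{\rho_k})F(G_0,\dots,G_k)\,\big|\,W_1\bigr).
\]
Both sides are polynomials in $\rho_1,\dots,\rho_k$ with coefficients in $L^2(\Omega;X)$. They agree on $[-1,1]^k$, so their coefficients agree. Hence
\[
P[\ell]f(W_1)=\E\bigl((P_0\otimes P[\ell_1]\otimes\dots\otimes P[\ell_k])F(G_0,\dots,G_k)\,\big|\,W_1\bigr).
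\]
By Fubini's theorem, $P[\ell_j]$ acting in the variable $G_j$ has norm at most $\|\ell_j\|_X$. Since $P_0$ and the conditional expectation are contractions, the lemma follows.
\end{proof}

\subsection{The gain from type}
Put $\sigma_s(\varphi):=\frac12(\varphi(s)-\varphi(-s))$.

\begin{lemma}\label{lem:gain}
If $0<s\le m^{-1/2}$, then $\|\sigma_s\|_X\le\nu_m(X)$.
\end{lemma}

\begin{proof}
First let $s=m^{-1/2}$. Take independent standard Gaussian vectors $G_1,\dots,G_m$ in $\R^N$, independent of $r=(r_1,\dots,r_m)$, and put $\eta=s\sum_ir_iG_i$. Given $r$, the vector $\eta$ is standard Gaussian and its cross-covariance with $G_i$ is $r_isI$. In particular, $\eta$ is independent of $r$. By \eqref{eq:Mehler},
\[
\E(r_if(G_i)|\eta,r)=r_iP_{r_is}f(\eta).
\]
Averaging over $r$ and over $i$ gives
\[
P[\sigma_s]f(\eta)=\E\Bigl(\frac1m\sum_{i=1}^mr_if(G_i)\,\Big|\,\eta\Bigr).
\]
By \eqref{eq:nu}, applied for fixed $G_1,\dots,G_m$, the right-hand side has norm at most $\nu_m(X)\|f\|_2$. For smaller $s$ we apply Lemma \ref{lem:blocks} with $k=1$ and $w_1=s\sqrt m$.
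\end{proof}

\section{$K$-convexity estimates: the upper bound}\label{sec:upper}

We will deduce Theorem \ref{thm:main}(i) from the following more precise statement.

\begin{theorem}\label{thm:upper}
Let $X$ be a Banach space. Suppose that $\nu_m(X)\le e^{-\delta}$ for some $m\ge2$ and $0<\delta\le1$. Then
\[
\kappa(X)\le\frac{10\sqrt m}{\delta}\Bigl(11+\log\frac1\delta\Bigr).
\]
\end{theorem}

For the proof we need an elementary computation.

\begin{lemma}\label{lem:signs}
Let $k$ be odd, and put $S=r_1+\dots+r_k$ and $R=r_1\cdots r_k$. Then $\E(RS^{-2})=0$, and $a_k:=|\E(R/S)|$ satisfies
\[
a_k\ge k^{-1/2},\qquad \E S^{-2}\le\tfrac52a_k .
\]
\end{lemma}

\begin{proof}
The sum $S$ is odd, and hence nonzero. Reversing all signs changes the sign of $RS^{-2}$, so this variable has mean zero.

For an odd integer $n$ we have $1/n=\int_0^{\pi/2}\sin(nv)\ud v$. Also $\E(Re^{ivS})=(i\sin v)^k$. Therefore
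\[
a_k=\int_0^{\pi/2}\sin^kv\ud v=\frac{(k-1)!!}{k!!}.
\]
Now $a_1=1$ and $a_{k+2}/a_k=(k+1)/(k+2)\ge\sqrt{k/(k+2)}$, so $a_k\ge k^{-1/2}$. Finally,
\[
\max_n\mathbb P(S=n)=\frac{k!!}{(k+1)!!}=\frac1{(k+1)a_k}\le a_k,
\]
and the sum of $n^{-2}$ over all odd integers $n$ equals $\pi^2/4<5/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By Lemma \ref{lem:basic} we may assume that $X$ is finite dimensional, so that $\kappa:=\kappa(X)$ is finite. Write $\nu=\nu_m(X)$. Fix an odd $k$, let $S$ and $R$ be as in Lemma \ref{lem:signs}, and put $s_*=1/(2k\sqrt m)$.

\smallskip
\emph{Step 1: a gain on the second derivative.} For $0<s\le s_*$ let
\[
\lambda_s(\varphi):=\E\bigl(R\,\varphi''(sS)\bigr).
\]
We apply Lemma \ref{lem:blocks} with $k+2$ intervals. On $k$ intervals of length $1/(2k)$ we use the functional $\sigma_{2ks}$, and on two intervals of length $1/4$ we use $\partial$. The resulting functional is $\frac1{16}\lambda_s$. Since $2ks\le m^{-1/2}$, Lemma \ref{lem:gain} and \eqref{eq:partial} give
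\begin{equation}\label{eq:lambda}
\|\lambda_s\|_X\le16\,\nu^k\kappa^2,\qquad 0<s\le s_* .
\end{equation}

\emph{Step 2: a quadratic inequality.} By Taylor's formula,
\[
\varphi(sS)=\varphi(0)+sS\varphi'(0)+s^2S^2\int_0^1(1-t)\varphi''(tsS)\ud t .
\]
Multiply by $R/(sS^2)$ and take expectations. The term with $\varphi(0)$ vanishes by Lemma \ref{lem:signs}. Taking $\varphi(\rho)=P_\rho f$, we obtain
\[
\E(R/S)\,\Pi f=\frac1s\,\E\bigl(RS^{-2}P_{sS}f\bigr)-s\int_0^1(1-t)P[\lambda_{ts}]f\ud t .
\]
Let $0<s\le s_*$. Then $|sS|\le1$, so $P_{sS}$ is a contraction. We take norms, use \eqref{eq:lambda}, and pass to the supremum over $N$ and $\|f\|_2\le1$. This gives
\[
a_k\kappa\le s^{-1}\E S^{-2}+8s\nu^k\kappa^2 .
\]
By Lemma \ref{lem:signs} it follows that
\begin{equation}\label{eq:quadratic}
\kappa\le\frac5{2s}+8\sqrt k\,\nu^ks\,\kappa^2,\qquad 0<s\le s_* .
\end{equation}

\emph{Step 3: absorption.} Let $k$ be the least odd integer with $\delta k\ge9+\log(1/\delta)$. Then $\delta k\le11+\log(1/\delta)$. Since $\sqrt{\delta k}\le e^{\delta k/2}$, we have
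\[
80\sqrt k\,\nu^k\le80\,\delta^{-1/2}e^{-\delta k/2}\le80\,e^{-9/2}<1 .
\]
Suppose that $\kappa\ge5/s_*$. Then $s=5/\kappa$ is admissible in \eqref{eq:quadratic}, and
\[
\kappa\le\tfrac12\kappa+40\sqrt k\,\nu^k\kappa<\kappa,
\]
which is impossible. Hence $\kappa<5/s_*=10k\sqrt m$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(i)}]
Let $T=T_p(X)\ge1$ and $m=\lceil eT^{p'}\rceil\le4T^{p'}$. By \eqref{eq:nutype} we have $\nu_m(X)\le e^{-1/p'}$. Theorem \ref{thm:upper} with $\delta=1/p'$, together with Lemma \ref{lem:basic}, yields
\[
K(X)\le\tfrac\pi2\kappa(X)\le32\,p'(11+\log p')\,T^{p'/2}.
\]
Since $p'\ge2$, this proves the assertion.
\end{proof}

\section{Ramifications of Theorem \ref{thm:upper}}\label{sec:ram}

\subsection{Optimality}
The function $f$ below is the Riesz product behind Bourgain's example \cite{Bou84}. We place it in a complex interpolation space (see \cite{BL76}) which has the prescribed type constant.

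\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(ii)}]
Put
\[
\theta=2/p'\in(0,1],\qquad\Lambda=T^{1/\theta},\qquad q=1+\Lambda^2,\qquad N=\lceil\Lambda^2/\theta^2\rceil .
\]
Then $\Lambda/\theta\le\sqrt N\le\sqrt2\,\Lambda/\theta$, and $\alpha:=\Lambda/\sqrt N\le1$. Let $Q=\{-1,1\}^N$ and define $f:Q\to\mathbb C^Q$ by
\[
f(x)(y)=\prod_{j=1}^N\bigl(1+ix_jy_j/\sqrt N\bigr).
\]
Let $X_0$ be $\mathbb C^Q$ with the supremum norm. Then $\|f(x)\|_{X_0}\le e^{1/2}$.

We define a second norm. Let $\eta_1,\dots,\eta_N$ be independent and take the values $1,-1,0$ with probabilities $\alpha/2$, $\alpha/2$, $1-\alpha$. Put $H_y=\prod_j(1+y_j\eta_j)$ and define $J:L^q(\Omega;\mathbb C)\to\mathbb C^Q$ by $JF(y)=\E(FH_y)$. This map is onto, because it sends $\prod_{j\in A}\eta_j$ to $\alpha^{|A|}\prod_{j\in A}y_j$. Let $X_1$ be $\mathbb C^Q$ with the quotient norm. By Khintchine's inequality $T_2(L^q)\le\sqrt{q-1}=\Lambda$. Type passes to quotients, so $T_2(X_1)\le\Lambda$.

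The function $F_x=\prod_j(1+ix_j\eta_j/\Lambda)$ satisfies $JF_x=f(x)$. Since $(1+\Lambda^{-2})^{q/2}\le e$, we have $\|F_x\|_q^q\le(1+2\alpha)^N$. Hence
\[
\|f(x)\|_{X_1}\le e^{2\alpha N/q}\le e^{2\sqrt N/\Lambda}.
\]
Next, $q'=1+\Lambda^{-2}$, and $2^t-1\le t$ for $0\le t\le1$. Therefore
\[
\|H_y\|_{q'}^{q'}=\bigl(1+\alpha(2^{\Lambda^{-2}}-1)\bigr)^N\le e^{\sqrt N/\Lambda}.
\]
So evaluation at $y$ has norm at most $e^{\sqrt N/\Lambda}$ on $X_1$. On $X_0$ it has norm $1$.

Let $X=[X_0,X_1]_\theta$, with $X=X_1$ if $\theta=1$. The map $(x_i)\mapsto\sum_ir_ix_i$ has norm $1$ from $\ell^1_n(X_0)$ to $L^2(\Omega;X_0)$, and norm at most $\Lambda$ from $\ell^2_n(X_1)$ to $L^2(\Omega;X_1)$. Since $1/p=1-\theta/2$, interpolation gives $T_p(X)\le\Lambda^\theta=T$. It also gives
\[
\|f(x)\|_X\le e^{1/2+2\sqrt2},\qquad |v(y)|\le e^{\sqrt2}\|v\|_X\quad(v\in X,\ x,y\in Q).
\]
The Rademacher projection of $f$ at $x$ is the function $y\mapsto iN^{-1/2}\sum_jx_jy_j$. Its value at $y=x$ has modulus $\sqrt N$. As $\frac12+3\sqrt2<5$, we conclude that
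\[
K(X)\ge e^{-5}\sqrt N\ge e^{-5}\Lambda/\theta=\tfrac12e^{-5}p'\,T^{p'/2}.\qedhere
\]
\end{proof}

\subsection{Copies of $\ell^1_n$}
We use the following theorem of Elton \cite{Elt83}. For every $\varepsilon>0$ there is $\delta_0\in(0,1)$ such that, if $y_1,\dots,y_m$ lie in the unit ball of a real Banach space and $\E\|\sum_ir_iy_i\|\ge(1-\delta_0)m$, then at least $m/4$ of these vectors are $(1+\varepsilon)$-equivalent to the unit vector basis of an $\ell^1$-space.

\begin{corollary}\label{cor:l1}
For every $\varepsilon>0$ there is $c(\varepsilon)>0$ such that every real Banach space $X$ contains a $(1+\varepsilon)$-isomorphic copy of $\ell^1_n$ for all $1\le n\le c(\varepsilon)K(X)^2$.
\end{corollary}

\begin{proof}
Choose $\delta\in(0,1)$ with $1-\delta-\sqrt{2\delta}\ge\sqrt{1-\delta_0}$, and let $m=4n$. If $c(\varepsilon)$ is small enough, Theorem \ref{thm:upper} and Lemma \ref{lem:basic} force $\nu_m(X)>e^{-\delta}>1-\delta$. So there are vectors $x_i$ with
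\[
\frac1m\sum_i\|x_i\|^2=1,\qquad\Bigl\|\frac1m\sum_ir_ix_i\Bigr\|_2\ge1-\delta .
\]
Then $\frac1m\sum_i\|x_i\|\ge1-\delta$. Write $x_i=\|x_i\|y_i$ with unit vectors $y_i$. We have
\[
\frac1m\sum_i\|x_i-y_i\|^2=2-\frac2m\sum_i\|x_i\|\le2\delta .
\]
Hence $Y=\frac1m\sum_ir_iy_i$ satisfies $\|Y\|_2\ge1-\delta-\sqrt{2\delta}$. Since $\|Y\|\le1$, we get $\E\|Y\|\ge\|Y\|_2^2\ge1-\delta_0$, and Elton's theorem applies.
\end{proof}

\begin{remark}
The order $K(X)^2$ is optimal. The spaces constructed above for $p=2$ have $T_2(X)\le T\le e^5K(X)$, with $T$ arbitrarily large. A $(1+\varepsilon)$-isomorphic copy of $\ell^1_n$ in such a space forces $\sqrt n\le(1+\varepsilon)e^5K(X)$.
\end{remark}

\subsection{Uniformly nonsquare spaces}
The \emph{von Neumann--Jordan constant} of $X$ is
\[
C_{\mathrm{NJ}}(X)=\sup_{(x,y)\ne(0,0)}\frac{\|x+y\|^2+\|x-y\|^2}{2(\|x\|^2+\|y\|^2)}=2\nu_2(X)^2 .
\]

\begin{corollary}
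Let $0<\varepsilon\le\frac12$. If $C_{\mathrm{NJ}}(X)\le2(1-\varepsilon)$, then $K(X)\le C\varepsilon^{-1}\log(1/\varepsilon)$. There is a space satisfying this hypothesis with $K(X)\ge c\,\varepsilon^{-1}$. Here $c,C>0$ are universal.
\end{corollary}

\begin{proof}
For the upper bound, apply Theorem \ref{thm:upper} with $m=2$ and $\delta=\varepsilon/2$. For the example, take $T=1$ and $p'=1/\varepsilon$ in Theorem \ref{thm:main}(ii). By \eqref{eq:nutype} this space has $\nu_2(X)^2\le4^{-\varepsilon}\le1-\varepsilon$.
\end{proof}

\subsection{Holomorphic extension}
In \cite{Pis82} $K$-convexity is deduced from holomorphy. Going in the opposite direction gives a polynomial bound for the angle.

\begin{corollary}
Let $X$ be a complex Banach space of type $p$, and put $\beta=1/(2e\kappa(X))$, so that $\beta\gtrsim(p'\log p')^{-1}T_p(X)^{-p'/2}$. Then $\|P_{e^{-z}}\|\le2$ on $L^2(\mu_N;X)$ for all $N$ and all $z$ with $|\operatorname{Im}z|\le\beta\operatorname{Re}z$.
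\end{corollary}

\begin{proof}
We may assume that $X$ is finite dimensional. Lemma \ref{lem:blocks} holds for complex functionals with the same proof. Applying it with $w_j=1/n$ and $\ell_j=\partial$ for $j=1,\dots,n$ recovers the classical estimate
\[
\|\Pi_n\|\le\frac{n^n}{n!}\kappa(X)^n\le(e\kappa(X))^n .
\]
Hence $\|P_{\pm i\beta}\|\le2$. We apply Lemma \ref{lem:blocks} again, to the evaluations at $\pm1$ and $\pm i\beta$. By continuity this gives $\|P_{a+ib}\|\le2$ for all real $a,b$ with $|a|+|b|/\beta\le1$. If $e^{-z}=a+ib$ with $z$ as in the statement, then
\[
|a|+|b|/\beta\le e^{-\operatorname{Re}z}(1+\operatorname{Re}z)\le1.\qedhere
\]
\end{proof}

\section{Applications and miscellanea}\label{sec:app}

\subsection{Duality and the $\ell$-position}
Let $C_q$ denote the cotype $q$ constant, defined with $L^2$-averages. By \cite{MP76} we have $T_s(X)\le K(X)C_{s'}(X^*)$ for $1<s\le2$. By \cite{FT79}, every $n$-dimensional space $E$ has a basis $(x_i)$ whose dual basis $(x_i^*)$ satisfies $\|\sum_ig_ix_i\|_2\|\sum_ig_ix_i^*\|_2\le\kappa(E)n$. The bounds of Section \ref{sec:upper} therefore give the following.

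\begin{corollary}
Let $X$ have type $p$, and put $A=Cp'\log(p')T_p(X)^{p'/2}$ with a suitable universal $C$. Then $T_s(X)\le A\,C_{s'}(X^*)$ for all $1<s\le2$. Moreover, every $n$-dimensional subspace of $X$ has a basis with
\[
\gamma\Bigl(\sum_{i=1}^nx_i\otimes x_i\Bigr)\,\gamma\Bigl(\sum_{i=1}^nx_i^*\otimes x_i^*\Bigr)\le An .
\]
\end{corollary}

\subsection{Decoupling}
We turn to the upper estimate in \eqref{eq:BDG}. A \emph{Paley--Walsh martingale} is a finite sum $\sum_kr_kv_k$ in which $v_k$ is an $X$-valued function of $r_1,\dots,r_{k-1}$. Its covariation form is $\sum_kv_k\otimes v_k$.

Let $\xi_1,\dots,\xi_n$ be independent random variables, and let $(\xi'_k)$ be an independent copy of this sequence. For $X$-valued functions $h_k$ consider the square integrable variables
\begin{equation}\label{eq:de}
d_k=h_k(\xi_1,\dots,\xi_{k-1},\xi_k),\qquad e_k=h_k(\xi_1,\dots,\xi_{k-1},\xi'_k).
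\end{equation}
The space $X$ has the \emph{decoupling property} if $\|\sum_kd_k\|_2\le D'\|\sum_ke_k\|_2$ for some constant $D'$ and all such sequences. We refer to \cite{CV11,CG21} for the formulation in terms of tangent sequences and for the independence of the exponent.

\begin{theorem}\label{thm:dec}
For a Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] There is a constant $D$ such that every Paley--Walsh martingale satisfies
\begin{equation}\label{eq:PW}
\Bigl\|\sum_kr_kv_k\Bigr\|_2^2\le D^2\,\E\gamma\Bigl(\sum_kv_k\otimes v_k\Bigr)^2 .
\end{equation}
\item[(ii)] The decoupling inequality holds for Paley--Walsh martingales.
\item[(iii)] $X$ has the decoupling property.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (iii) implies (ii). Also (ii) implies (i), because Gaussian sums dominate Rademacher sums. Assume (i).

\smallskip
\emph{Step 1: finite cotype.} We recall an example of Garling \cite{Gar90}. In $\ell^\infty(\{-1,1\}^n)$ put $v_k(y)=y_k\mathbf 1_{\{y_j=r_j\text{ for all }j<k\}}$. Evaluating at $y=r$ gives $\|\sum_kr_kv_k\|\ge n$. On the other hand,
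\[
\Bigl\|\sum_kg_kv_k\Bigr\|\le3\max_j\Bigl|\sum_{k\le j}g_kr_k\Bigr|,
\]
so $\gamma(\sum_kv_k\otimes v_k)\le6\sqrt n$ by Doob's inequality. Hence $X$ does not contain the spaces $\ell^\infty_n$ uniformly. By the theorems of Maurey and Pisier \cite{MP76} (see also \cite[Chapter 7]{HNVW2}), $X$ has finite cotype, and there is $C_X$ such that
\begin{equation}\label{eq:GR}
\Bigl\|\sum_kg_kx_k\Bigr\|_2\le C_X\Bigl\|\sum_kr_kx_k\Bigr\|_2
\end{equation}
for all finite sequences in $X$.

\smallskip
\emph{Step 2: comparison of Gaussian characteristics.} For sequences as in \eqref{eq:de} put
\[
A^2=\E\gamma\Bigl(\sum_kd_k\otimes d_k\Bigr)^2,\qquad B^2=\E\gamma\Bigl(\sum_ke_k\otimes e_k\Bigr)^2 .
\]
Both quantities are finite. Fix a positive integer $L\ge4D^2C_X^2$. We claim that
\begin{equation}\label{eq:AB}
A\le3\cdot2^LB .
\end{equation}

Let $\Gamma=\{-1,1\}^L$, a group under coordinatewise multiplication with unit $\mathbf 1$. For $k\le n$ and $s\in\Gamma$ take a copy $\xi_{k,s}$ of $\xi_k$ and a standard Gaussian variable $g_{k,s}$. Take also uniform random elements $\omega_k=(\omega_{kl})_{l\le L}$ of $\Gamma$. All these variables are independent. Define
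\[
x_{k,s}=h_k(\xi_{1,\omega_1},\dots,\xi_{k-1,\omega_{k-1}},\xi_{k,s}),\qquad
v_{kl}=\sum_{s\in\Gamma}s_l\,g_{k,s}x_{k,s}.
\]
When all $\xi_{k,s}$ and $g_{k,s}$ are fixed, $v_{kl}$ depends only on $\omega_1,\dots,\omega_{k-1}$. So $M=\sum_{k,l}\omega_{kl}v_{kl}$ is conditionally a Paley--Walsh martingale, with the pairs $(k,l)$ in lexicographic order.

For $t\in\Gamma$ write $x_k^t=x_{k,\omega_kt}$ and $g_k^t=g_{k,\omega_kt}$. Given $\omega$, the substitution $s=\omega_kt$ only relabels independent copies. Hence $(x_k^{\mathbf 1})_k$ has the law of $(d_k)_k$, and $(x_k^t)_k$ has the law of $(e_k)_k$ for $t\ne\mathbf 1$. Also, the $g_k^t$ are independent standard Gaussian variables, independent of all the $x_k^t$. Thus $Z_t=\sum_kg_k^tx_k^t$ satisfies $\|Z_{\mathbf 1}\|_2=A$, and $\|Z_t\|_2=B$ for $t\ne\mathbf 1$. We have
\[
v_{kl}=\omega_{kl}\sum_tt_l\,g_k^tx_k^t,\qquad M=\sum_t\Bigl(\sum_lt_l\Bigr)Z_t,
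\]
and therefore
\begin{equation}\label{eq:Mlow}
\|M\|_2\ge L(A-2^LB).
\end{equation}

To estimate the Gaussian characteristic, take new independent Gaussian variables $g'_{kl}$. Then
\[
\sum_{k,l}g'_{kl}v_{kl}=\sqrt L\sum_t\sum_k\zeta_k^t\,g_k^tx_k^t,\qquad
\zeta_k^t=L^{-1/2}\sum_lg'_{kl}\omega_{kl}t_l .
\]
For fixed $t$, the $\zeta_k^t$ are independent standard Gaussian variables, independent of $(g_k^t,x_k^t)_k$. By \eqref{eq:GR} and the symmetry of the $g_k^t$, the sum over $k$ has norm at most $C_X\|Z_t\|_2$. We apply \eqref{eq:PW} conditionally and integrate, which gives
\[
\|M\|_2\le DC_X\sqrt L\,(A+2^LB)\le\tfrac12L\,(A+2^LB).
\]
Together with \eqref{eq:Mlow}, this proves \eqref{eq:AB}.

\smallskip
\emph{Step 3: conclusion.} Use the variables $x_{k,s}$ of Step 2 with $L=1$. The pairs $(x_{k,\omega_k},x_{k,-\omega_k})_k$ have the joint law of $(d_k,e_k)_k$, and
\[
x_{k,\omega_k}-x_{k,-\omega_k}=\omega_k(x_{k,1}-x_{k,-1}).
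\]
The sum of these differences is conditionally a Paley--Walsh martingale. So \eqref{eq:PW}, the triangle inequality for Gaussian sums, and \eqref{eq:AB} give
\begin{equation}\label{eq:diff}
\Bigl\|\sum_k(d_k-e_k)\Bigr\|_2\le D(A+B)\le2^{L+2}DB,
\end{equation}
where $L$ is again the integer fixed in Step 2.

Let $m_k=\E(e_k|\xi_1,\dots,\xi_n)$, which is a function of $\xi_1,\dots,\xi_{k-1}$. Replacing $h_k$ by $h_k-m_k$ does not change $d_k-e_k$. Hence \eqref{eq:diff} remains true with $B$ computed for the sequence $(e_k-m_k)$. Given $(\xi_k)$, the terms of this sequence are independent and centered. By \eqref{eq:GR}, symmetrization, and Jensen's inequality, this new value of $B$ is at most
\[
2C_X\Bigl\|\sum_k(e_k-m_k)\Bigr\|_2\le4C_X\Bigl\|\sum_ke_k\Bigr\|_2 .
\]
Thus (iii) holds with $D'=1+2^{L+4}DC_X$.
\end{proof}

\begin{remark}
A UMD$^-$ space in the sense of \cite[Subsection 6.3]{Y20} satisfies condition (ii) by definition. Hence every UMD$^-$ space has the decoupling property. We do not know whether the converse holds.
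\end{remark}

\begin{thebibliography}{99}

\bibitem{BL76}
J.~Bergh and J.~L\"ofstr\"om.
\newblock {\em Interpolation spaces. An introduction}.
\newblock Springer, Berlin, 1976.

\bibitem{Bou84}
J.~Bourgain.
\newblock On martingales transforms in finite dimensional lattices with an appendix on the $K$-convexity constant.
\newblock {\em Math. Nachr.}, 119:41--53, 1984.

\bibitem{CG21}
S.G. Cox and S.~Geiss.
\newblock On decoupling in Banach spaces.
\newblock {\em J. Theoret. Probab.}, 34, 2021. arXiv:1805.12377.

\bibitem{CV11}
S.G. Cox and M.C. Veraar.
\newblock Vector-valued decoupling and the Burkholder--Davis--Gundy inequality.
\newblock {\em Illinois J. Math.}, 55(1):343--375, 2011.

\bibitem{Elt83}
J.~Elton.
\newblock Sign-embeddings of $\ell_1^n$.
\newblock {\em Trans. Amer. Math. Soc.}, 279(1):113--124, 1983.

\bibitem{FT79}
T.~Figiel and N.~Tomczak-Jaegermann.
\newblock Projections onto Hilbertian subspaces of Banach spaces.
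\newblock {\em Israel J. Math.}, 33(2):155--171, 1979.

\bibitem{Gar90}
D.J.H. Garling.
\newblock Random martingale transform inequalities.
\newblock In {\em Probability in Banach spaces 6}, pages 101--119. Birkh\"auser, Boston, 1990.

\bibitem{HNVW2}
T.P. Hyt\"onen, J.M.A.M. van Neerven, M.C. Veraar, and L.~Weis.
\newblock {\em Analysis in Banach spaces. Vol. II}.
\newblock Springer, Cham, 2017.

\bibitem{Mau03}
B.~Maurey.
\newblock Type, cotype and $K$-convexity.
\newblock In {\em Handbook of the geometry of Banach spaces, Vol. 2}, pages 1299--1332. North-Holland, Amsterdam, 2003.

\bibitem{MP76}
B.~Maurey and G.~Pisier.
\newblock S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach.
\newblock {\em Studia Math.}, 58(1):45--90, 1976.

\bibitem{MN08}
M.~Mendel and A.~Naor.
\newblock Metric cotype.
\newblock {\em Ann. of Math. (2)}, 168(1):247--298, 2008.

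\bibitem{vN26}
J.M.A.M. van Neerven.
\newblock Dimension-free $H^\infty$-calculus of angle $<\pi/2$ for UMD-valued Ornstein--Uhlenbeck operators.
\newblock arXiv:2609.04974, 2026.

\bibitem{OAI26}
OpenAI.
\newblock The cotype--cotype conjecture under the approximation property.
\newblock Preprint, github.com/openai/math, 2026.

\bibitem{Pis80}
G.~Pisier.
\newblock Un th\'eor\`eme sur les op\'erateurs lin\'eaires entre espaces de Banach qui se factorisent par un espace de Hilbert.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 13(1):23--43, 1980.

\bibitem{Pis82}
G.~Pisier.
\newblock Holomorphic semigroups and the geometry of Banach spaces.
\newblock {\em Ann. of Math. (2)}, 115(2):375--392, 1982.

\bibitem{Y20}
I.S. Yaroslavtsev.
\newblock Burkholder--Davis--Gundy inequalities in UMD Banach spaces.
\newblock {\em Comm. Math. Phys.}, 379(2):417--459, 2020.

\end{thebibliography}

\end{document}
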